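# The Kodaira dimension of $A_g$ in every characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the coarse moduli space $A_g$ of principally polarised abelian varieties of dimension $g\ge150$ is of general type over every algebraically closed field, including those of characteristic 2 and 3. The obstacle is the wild ramification of the moduli stack over $A_g$. We bound its different at an arbitrary divisorial valuation, using filtrations of the Galois module which carries the Serre–Tate parameters and the values of theta functions at $p$-torsion points. As a consequence, modular forms divisible by suitable powers of a cusp form and of the Hasse invariant define pluricanonical forms which are regular on every model.

*Keywords:* Siegel modular variety, Kodaira dimension, wild ramification, Hasse invariant.

## 1. Introduction

Let $k$ be an algebraically closed field of characteristic $p>0$, let $A_g$ be the coarse moduli space of principally polarised abelian varieties of dimension $g$ over $k$, and let $F$ be its function field, of transcendence degree $d=g(g+1)/2$. Call an $m$-canonical form of $F$ *regular* if it has no pole at any divisorial valuation. We say that $A_g$ is *of general type* if, for some $m$, the ratios of regular $m$-canonical forms generate $F$. The canonical divisor of every normal proper model is then big, and the definition needs no resolution of singularities.

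Over $\mathbf C$, the variety $A_g$ is of general type for $g\ge7$, by the work of Tai [13], Freitag [4] and Mumford [12]; Wang [14] has recently shown that $A_6$ has Kodaira dimension 0. The proof of general type has a global part, which constructs cusp forms, and a local part, which extends pluricanonical forms across quotient singularities by the Reid–Tai criterion (see also [1]). The global part survives reduction modulo $p$. The local part survives when $p>2g+1$, for then no automorphism has order $p$. For a given $p$, this covers only finitely many $g$. Our purpose is to prove that

$$A_g\text{ is of general type for every } g\ge150\text{ and every }p.$$

The cases $p=2$ and $p=3$ are included. We know of no earlier result in print asserting general type in the wild range $p\le 2g+1$.

There is no substitute for the Reid–Tai criterion in that range; finding one is Problem 3.1 of Yasuda's survey [17]. Criteria are known for linear actions of cyclic $p$-groups (see [17]) and for permutation actions [18], and Yamamoto [16] showed that one cannot reduce to cyclic subgroups. The stabilisers on the moduli stack are large and non-commutative, and they act non-linearly. We therefore do not try to prove that the singularities are canonical. We show instead that a power of the Hasse invariant absorbs any poles.

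Several ideas are borrowed. The comparison of a Galois-stable lattice with a rational one underlies Fröhlich's module resolvents and the $v$-function of Wood and Yasuda [15]. The inequality $a\ge0$ below is an analogue of the $F$-purity of permutation invariants [8]. Lemma 11 adapts the arguments of Ein–Lazarsfeld [2] and Hacon [6] on pluri-theta divisors. For elliptic curves, the interplay between $p$-torsion and wild reduction was studied by Liedtke and Schröer [10].

Here is an outline of the proof. Fix a divisorial valuation $v$. A modular form $f$ of weight $m(g+1)$ gives an $m$-canonical form which has no pole at $v$ exactly when $v(f)+mb\ge m$, where $b$ is a log discrepancy. We have $b\ge-\delta$, where $\delta$ is the logarithmic different of the field over which the generic abelian variety becomes semistable. Let $(p-1)h$ be the valuation of the Hasse invariant, and put $a=b+(g+1)h$.

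The number $a$ is the order of a form fixed by the Cartier operator, so $a\ge0$. More precisely, the Serre–Tate parameters grade the separable closure of $F$ by a finite Galois module, and each level of a stable filtration of this module makes its own contribution to $a$. Many levels are isomorphic, so $a$ controls the ramification of the $p$-torsion. Theta functions transfer this control to the prime-to-$p$ torsion and give $\delta\le24h+5a$. For large $g$ it follows that $b+(g-9)h\ge a/2$, and an integrality argument gives $a\ge2$. This works for $g\ge8p+7$. For larger $p$ the wild inertia is commutative, and a direct argument applies.

## 2. Contents

§3 collects facts about differents and lattices over a valued field. §4 attaches the invariants $a,b,h,\delta$ to a valuation of $F$. The filtered Galois module is studied in §5 and the theta functions in §6. Wild valuations are treated in §7 and tame ones in §8. The theorem is deduced in §9.

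## 3. Differents and lattices

Let $K$ be a field of characteristic $p$, complete for a discrete valuation $v$ with $v(K^\times)=\mathbf Z$. Assume that its residue field is separably closed and has a $p$-basis of $d-1$ elements. Extend $v$ to a separable closure $K^s$; it will never be renormalised. Let $\mathfrak o$ be the ring of integers of $K^s$ and $\kappa$ its residue field.

All extensions of $K$ below are finite and contained in $K^s$. For such an extension $L$, we write $\mathfrak o_L$, $\pi_L$, $G_L$ for the ring of integers, a uniformiser, and $\operatorname{Gal}(K^s|L)$. If $x$ lies in a $G_L$-set, $L(x)$ is its field of definition. The group $G_K$ acts trivially on $\kappa$. It is an extension of $\prod_{l\ne p}\mathbf Z_l$ by a pro-$p$ group, the wild inertia.

Let $\mathfrak d(L'|L)$ be the valuation of the different of $L'|L$, and put
$$\delta(L'|L)=\min_{x\in L'^\times}\bigl(v(\operatorname{Tr}x)-v(x)\bigr)=\mathfrak d(L'|L)-v(\pi_L)+v(\pi_{L'}).$$

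**LEMMA 1.** — *(a) The function $\delta$ is additive in towers, vanishes exactly on tame extensions, and is at most $\mathfrak d$.*

*(b) If $L|K$ is wild, then $\mathfrak d(L|K)\ge1$. If it is cyclic of degree $p$, then $\delta(L|K)\ge1-1/p$.*

*(c) Put $K_{(m)}=K(\pi_K^{1/m})$ for $m$ prime to $p$. Then $\mathfrak d(L'K_{(m)}|LK_{(m)})\to\delta(L'|L)$ as $m\to\infty$.*

*(d) If $L_1,L_2$ contain $L$, then $\delta(L_1L_2|L_2)\le\delta(L_1|L)$. Hence $\delta(L_1L_2|L)\le\delta(L_1|L)+\delta(L_2|L)$.*

Parts (a) and (b) are standard, and (c) follows from (a). For (d), take a basis $(x_i)$ of $\mathfrak o_{L_1}$ over $\mathfrak o_L$, with dual basis $(y_i)$. Every $z\in L_1L_2$ equals $\sum y_i\operatorname{Tr}_{L_1L_2|L_2}(x_iz)$. This proves the inequality for $\mathfrak d$, and (c) gives it for $\delta$. ∎

The $L$-space $\Omega_L$ of differentials has dimension $d$. Let $\Omega_L^{\log}$ be the $\mathfrak o_L$-module generated by the forms $dx/x$. It has the basis $d\log t_i$, where $t_1=\pi_L$ and $t_2,\dots,t_d$ lift a $p$-basis of the residue field. For an $m$-canonical form $\alpha$, let $v_L(\alpha)$ be the valuation of its coefficient in this basis. The Hurwitz formula says that $\Omega^{\log}_L\otimes\mathfrak o_{L'}$ has colength $\delta(L'|L)$ in $\Omega_{L'}^{\log}$, where the colength is the valuation of the determinant. Thus
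$$v_{L'}(\alpha)=v_L(\alpha)+m\,\delta(L'|L).$$

**LEMMA 2.** — *The Cartier operator satisfies $v_L(\mathsf C\alpha)\ge v_L(\alpha)/p$ for $\alpha\in\bigwedge^d\Omega_L$.*

Write the coefficient of $\alpha$ as $\sum_I x_I^pt^I$, with exponents in $[0,p-1]$. Its valuation is the least valuation of a term, and the coefficient of $\mathsf C\alpha$ is $x_0$. ∎

Let $V$ be a finite-dimensional $L$-space. A *lattice* of $V$ is a $G_L$-stable $\mathfrak o$-module $\Lambda$ spanned by a basis of $V\otimes K^s$. It is *rational* if the basis can be chosen in $V$. Write $v_\Lambda(x)$ for the least valuation of a coordinate of $x$ in such a basis.

Two lattices $\Lambda,\Lambda'$ have elementary divisors, with valuations $w_1,\dots,w_n$. Their *distance* is $\sum|w_i|$, the sum of their colengths in $\Lambda+\Lambda'$. Their *spread* is $\max w_i-\min w_i$, which is the oscillation of $v_\Lambda-v_{\Lambda'}$. Let $\operatorname{sp}(\Lambda)$ be the infimum of the spreads between $\Lambda$ and the rational lattices.

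Subspaces and quotients of $V$ inherit lattices, rational ones from rational ones. Passing to a subspace does not increase $\operatorname{sp}$. We also have
$$\operatorname{sp}(\operatorname{End}\Lambda)\le2\operatorname{sp}(\Lambda),\qquad \operatorname{sp}(\Lambda^{\otimes n})\le n\operatorname{sp}(\Lambda).$$

**LEMMA 3.** — *(a) The spread between $\bigwedge^j\Lambda$ and $\bigwedge^j\Lambda'$ is at most the distance between $\Lambda$ and $\Lambda'$.*

*(b) If $V$ is filtered by subspaces, the sum of the distances on the graded pieces is at most the distance on $V$.*

Part (a) is read off from the $w_i$. For (b), colengths are additive in a filtration, and $\operatorname{gr}(\Lambda+\Lambda')$ contains $\operatorname{gr}\Lambda+\operatorname{gr}\Lambda'$. ∎

**LEMMA 4.** — *Let $\Lambda$ be a lattice of the $L$-space $V$.*

*(a) Let $0\neq x\in V\otimes L'$. Suppose that its $[L':L]$ conjugates $\gamma x$ are orthogonal, meaning that $v_\Lambda(\sum c_\gamma\,\gamma x)=\min v(c_\gamma)+v_\Lambda(x)$ for all scalars $c_\gamma$. Then $\mathfrak d(L'|L)\le\operatorname{sp}(\Lambda)$.*

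*(b) If $\Lambda$ is a direct sum of rank-one modules $\Lambda_z$ permuted by $G_L$, then $\operatorname{sp}(\Lambda)\le\max_z\mathfrak d(L(z)|L)+v(\pi_L)$.*

For (a), let $\Lambda'$ be rational. Scale $x$ by an element of $L'^\times$ so that $v_{\Lambda'}(x)=-\mathfrak d(L'|L)$. Then $v_{\Lambda'}(\operatorname{Tr}x)\ge0$, whereas $v_\Lambda(\operatorname{Tr}x)=v_\Lambda(x)$.

For (b), pick one $z$ in each orbit, and a vector $x_z\in\Lambda_z$ defined over $L(z)$ with $0\le v_\Lambda(x_z)<v(\pi_L)$. The traces of the vectors $yx_z$, for $y\in\mathfrak o_{L(z)}$, span a rational lattice inside $\Lambda$. By dual bases, it contains the product of $x_z$ and the different of $L(z)|L$. ∎

## 4. The case of the moduli space

We use the following results of Faltings and Chai [3, IV.5, V.1–2]. The moduli stack has a smooth proper compactification $\overline{\mathcal A}_g$ over $\mathbf Z$, with geometrically irreducible fibres, whose boundary $D$ is a relative normal crossings divisor. A principally polarised abelian variety with semistable reduction over a discrete valuation ring defines a point of $\overline{\mathcal A}_g$ over that ring. The Hodge bundle $\mathbb E$ satisfies $\operatorname{Sym}^2\mathbb E\cong\Omega^1(\log D)$ by the Kodaira–Spencer map. Modular forms of weight $w$ are the sections of $(\det\mathbb E)^w$, and for sufficiently divisible $w$ their ratios generate $F$.

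The generic automorphism group is $\{\pm1\}$, so the stack is generically étale over $A_g$. A modular form of weight $m(g+1)$ is therefore an $m$-canonical form of $F$.

**LEMMA 5.** — *For $g\ge3$, there is a non-zero modular form $\chi$ over $k$, of some weight $w>0$, which vanishes to order at least $w/9$ along every component of $D$.*

Over $\mathbf C$, take the eighth power of the product of the even theta constants, as in [12]. Its weight is $w=2^{g+1}(2^g+1)$. A component of $D$ corresponds to an integral positive semidefinite symmetric matrix $B\ne0$. Along it, $\theta[\epsilon,\epsilon']^8$ has order at least $\min{}^t\!yBy$, taken over the integral vectors $y\equiv\epsilon\pmod 2$.

This minimum is $\ge1$ for at least $2^{g-1}$ non-zero values of $\epsilon$, and each of these occurs in $2^{g-1}$ even characteristics. The total order is thus at least $2^{2g-2}\ge w/9$. The forms over $\mathbf Z$ with this weight and order make up a non-zero finitely generated group. An element not divisible by $p$ has non-zero reduction. ∎

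Fix a divisorial valuation $v$ of $F$, and let $K$ be the completion of the strict henselisation of $F$ at $v$. Then §3 applies, and $\Omega_K=\Omega_F\otimes K$. Let $A$ be the generic polarised abelian variety over $K^s$. Let $\mathcal A$ be its semi-abelian model over $\mathfrak o$, with special fibre $\mathcal A_0$, and let $E$ be the module of invariant differentials of $\mathcal A$.

The semilinear automorphisms of $A$ form an extension $\tilde G$ of $G_K$ by $\{\pm1\}$. A *model* of $A$ over $L$ is a continuous splitting of this extension over $G_L$.

The group $\tilde G$ acts on $\mathcal A_0$ through a finite group $H$ containing $-1$. The kernel is a model over a Galois extension $L_v$ of $K$, with group $H/\{\pm1\}$. This model has unipotent $\ell$-adic monodromy for $\ell\ne p$, so it is semistable [5, 3.5]. Every field over which $A$ has a semistable model contains $L_v$. Call $v$ *tame* or *wild* according as $L_v|K$ is, and put
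$$\delta=\delta(L_v|K).$$

The Kodaira–Spencer map identifies $\operatorname{Sym}^2E$ with a lattice of $\Omega_K$ contained in $\Omega^{\log}_{L_v}\otimes\mathfrak o$. Define $b$ by declaring its colength to be $b+\delta$. In particular,
$$b\ge-\delta.\tag{1}$$

For a modular form $f$, let $v(f)\ge0$ be its valuation with respect to $\det E$. If $f$ has weight $m(g+1)$, the associated form has $v_K(f)=v(f)+mb$. Hence
$$f\text{ has no pole at }v\iff v(f)+mb\ge m.\tag{2}$$

Finally, let $\mathrm{Ha}$ be the Hasse invariant, of weight $p-1$, and put
$$h=v(\mathrm{Ha})/(p-1),\qquad a=b+(g+1)h.$$

We shall prove that $b+(g-9)h\ge1$ whenever $L_v\ne K$. It will be convenient to set
$$(\ell,N,\varepsilon)=(2,\,p,\,2h)\ \text{ if }p\ne2,\qquad(\ell,N,\varepsilon)=(3,\,4,\,6h)\ \text{ if }p=2.$$

## 5. Filtered Galois modules

The abelian variety $A$ is ordinary. Let $T$ be the character group of the connected part of $A[p^\infty]$. It is a free $\mathbf Z_p$-module of rank $g$ on which $\tilde G$ acts. Put $\bar T=T/pT$ and $M=\operatorname{Sym}^2(T/NT)$. Since $-1$ acts trivially on $M$, this is a $G_K$-module.

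Through the polarisation, $A[N]$ is an extension of $T/NT$ by $\operatorname{Hom}(T,\mu_N)$. Its class is an equivariant pairing $q$ on $T/NT$ with values in $K^{s\times}/(K^{s\times})^N$, the Serre–Tate pairing. It is symmetric. By Katz's theorem [9, 3.7.1], the Kodaira–Spencer map sends $\omega_\tau\omega_{\tau'}$ to $\pm\,d\log q(\tau,\tau')$, where $\omega_\tau=\tau^*(dx/x)$. (Katz works in the completed local ring at an ordinary point. Its fraction field is separable over $F$, so these statements hold generically.)

Choose a basis $(\tau_i)$ of $T$ and representatives $q_{ij}$ of $q(\tau_i,\tau_j)$, for $i\le j$. The form $\eta=\bigwedge d\log q_{ij}$ is non-zero, so the $q_{ij}$ are a $p$-basis of $K^s$. We obtain a $G_K$-equivariant grading
$$K^s=\bigoplus_{m\in M}K^s_m,\qquad K^s_m=q(m)\,(K^s)^N.$$

The Hasse invariant is $(\omega_{\tau_1}\wedge\dots\wedge\omega_{\tau_g})^{p-1}$. Therefore $\eta$ is defined over a tame extension of $K$, and $v_L(\eta)=a+\delta(L|K)$.

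**LEMMA 6.** — *If $y\in L$ has component $1$ in degree $0$, then $v(y)\le(N-1)(a+\delta(L|K))$. In particular $a\ge0$.*

After a tame extension of $L$, the form $\eta$ is defined over $L$. Writing $N=p^n$, we have $\mathsf C^n(y\eta)=\eta$. Lemma 2 gives $Nv_L(\eta)\ge v(y)+v_L(\eta)$. ∎

**PROPOSITION 7.** — *Let $L\subset L'$, and let $M_0\subset\dots\subset M_r$ be $G_L$-stable subgroups of $M$. Let $m_i\in M_i/M_{i-1}$ be fixed by $G_{L'}$. Then*
$$\sum_{i=1}^r\delta(L(m_i)|L)\le(N-1)\bigl(a+\delta(L'|K)\bigr).$$
*If $L=K$ and $L'|K$ is tame, at most $2(N-1)a$ of the $m_i$ fail to be fixed by $G_K$.*

The sum of the $K^s_m$, for $m$ in the coset $m_i$, is a vector space over $(K^s)^N$ with a semilinear action of the stabiliser of $m_i$. By Hilbert's theorem 90, it contains a non-zero element $x_i\in L(m_i)$. Put
$$y_i=\operatorname{Tr}_{L(m_i)|L}(x_i)/x_i,$$
so that $v(y_i)\ge\delta(L(m_i)|L)$.

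The conjugates of $x_i$ are supported on distinct cosets of $M_{i-1}$ in $M_i$. Hence $y_i-1$ is supported on $M_i\smallsetminus M_{i-1}$. By induction on $r$, the product $y_1\cdots y_r$ has component $1$ in degree $0$. Lemma 6 now gives the inequality.

Suppose that $L=K$ and that $K(m_i)|K$ is tame of degree $e\ge2$. We may multiply $x_i$ by an $N$-th power so that $v(x_i)\equiv1/e\pmod{\mathbf Z}$. The valuation of its trace is an integer $\ge v(x_i)$, so $v(y_i)\ge1-1/e\ge1/2$. This proves the last assertion. ∎

For $\tau\in T/NT$, the pair $\{\pm\tau\}$ has a field of definition $L(\pm\tau)$. Put $r=\lfloor(g-1)/2\rfloor$.

**PROPOSITION 8.** — *Let $K_0|K$ be a tame extension such that the preimage of $G_{K_0}$ in $\tilde G$ acts on $T/NT$ through $\pm\Gamma$, where $\Gamma$ is a $p$-group. Let $\tau\in T/NT$ have order $N$. Then there is a tower $K_0\subset\dots\subset K_t=K_0(\pm\tau)$, with $t=2$ for $p\ne2$ and $t=4$ for $p=2$, such that*
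$$r\,\delta(K_i|K_{i-1})\le(N-1)\bigl(a+\delta(K_i|K)\bigr)\qquad(1\le i\le t).$$

For $p=2$, we may assume that $-1\in\Gamma$. We construct subgroups $\Gamma=\Gamma_0\supset\Gamma_1\supset\cdots$ corresponding to the $K_i$. By proposition 7, it suffices to find at each step a $\Gamma_{i-1}$-stable chain in $M$ with $r$ successive quotients, each containing an element with stabiliser $\Gamma_i$.

If $S\subset\bar T$ is a stable subspace, then $S\bar T/SS\cong S\otimes\bar T/S$ is a subquotient of $M$. A $p$-group fixes a full flag in each factor, and acts trivially on its graded pieces. So this subquotient has a filtration with $\dim S$ quotients isomorphic to $\bar T/S$, and another with $g-\dim S$ quotients isomorphic to $S$.

Take $S$ of dimension $r$, and let $\Gamma_1$ be the stabiliser of $\bar\tau\bmod S$. The first filtration serves for this step. The subspace $S+\mathbf F_p\bar\tau$ is $\Gamma_1$-stable and has codimension at least $r$. The second filtration, applied to it, serves for the stabiliser $\Gamma_2$ of $\bar\tau$. This settles the case of odd $p$.

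Let $p=2$. For $\gamma\in\Gamma_2$, write $\gamma\tau=\tau+2c(\gamma)$, where $c$ is a cocycle with values in $\bar T$. Choose a $\Gamma_2$-stable flag
$$\mathbf F_2\bar\tau=S_0\subset\dots\subset S_{2r},\qquad\dim S_i=i+1,$$
and now put $S=S_r$. Let $\tilde S_i$ be the preimage of $S_i$ in $T/4T$, and choose $e_i\in\tilde S_i\smallsetminus\tilde S_{i-1}$. Set $\Gamma_3=c^{-1}(S)$ and $\Gamma_4=c^{-1}(S_0)$. The latter is the stabiliser of $\{\pm\tau\}$. Identifying $2M$ with $\operatorname{Sym}^2\bar T$, consider the chains
$$M_i=\tau\tilde S_i+2(\bar TS_i+SS)\quad(0\le i\le r),\qquad M'_i=\tau\tilde S_i+2SS_i\quad(r\le i\le2r).$$

They are stable under $\Gamma_2$ and $\Gamma_3$ respectively. In both cases $\gamma(\tau e_i)-\tau e_i\equiv2c(\gamma)\bar e_i$ modulo the preceding term of the chain. Since the symmetric algebra of $\bar T$ is a domain,
$$M_{i-1}\cap2M=2(\bar TS_{i-1}+SS),\qquad M'_{i-1}\cap2M=2(S_0\bar T+SS_{i-1}).$$

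For $i\le r$, the first group contains $2c(\gamma)\bar e_i$ exactly when $c(\gamma)\in S$. For $i>r$ and $c(\gamma)\in S$, the second contains it exactly when $c(\gamma)\in S_0$. The classes of the $\tau e_i$ therefore have stabilisers $\Gamma_3$ and $\Gamma_4$ respectively. ∎

In the next two corollaries we assume that
$$g\ge150\quad\text{and}\quad g\ge8p+7.\tag{$*$}$$
Then $r\ge74$ and $r\ge4(N-1)$.

**COROLLARY 9.** — *There is a model of $A$ over an extension $K'$ such that, for all $\tau\in T/NT$,*
$$\delta(K'|K)=0,\quad\delta(K'(\tau)|K')\le\tfrac79a\quad(p\ne2);\qquad\delta(K'|K)\le\tfrac15a,\quad\delta(K'(\tau)|K')\le\tfrac25a\quad(p=2).$$

A field $K_0$ as in proposition 8 exists, by the structure of $G_K$. At each step of the tower, $a+\delta(K_i|K)$ is multiplied by at most $r/(r-N+1)$. Hence $\delta(K_0(\pm\tau)|K_0)$ is at most $((4/3)^2-1)a=7a/9$ for odd $p$, and at most $((74/71)^4-1)a\le a/5$ for $p=2$. The same bound holds for elements of smaller order, which are multiples of elements of order $N$.

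For odd $p$, take $K'=K_0$, with the model whose Galois group acts through $\Gamma$.

For $p=2$, fix $\tau_0$ of order 4. Take $K'=K_0(\pm\tau_0)$, with the model for which $\tau_0$ is rational. An element which fixes $\tau_0$ and preserves both $\{\pm\tau\}$ and $\{\pm(\tau+\tau_0)\}$ fixes $\tau$. Now apply lemma 1(d). ∎

**COROLLARY 10.** — *If $a<2$, then $A$ has a model over $K$ for which $G_K$ acts trivially on $T/NT$.*

Wild inertia acts trivially on simple $\mathbf F_p$-modules. By proposition 7, the module $\operatorname{Sym}^2\bar T$ has fewer than $4(N-1)$ non-trivial composition factors, hence fewer than $g/2$.

On the semisimplification $\bigoplus U_j$ of $\bar T$, the group $\tilde G$ acts through the group generated by $-1$ and an element $\gamma$ of order prime to $p$. Suppose that $\gamma\ne\pm1$. We count non-trivial factors of $\operatorname{Sym}^2\bar T$.

- Suppose that $\gamma$ is not $\pm1$ on $U_j$, and let $e=\dim U_j$. Its eigenvalues on $U_j$ are distinct, differ from $\pm1$, and lie in $\mathbf F_{p^e}$. At most $e/2$ of the $e(e+1)/2$ eigenvalues on $\operatorname{Sym}^2U_j$ equal 1. So $\operatorname{Sym}^2U_j$ has at least $e/2$ non-trivial factors.
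- Suppose that $\gamma$ is $\pm1$ on $U_j$, which is then a line. Choose $U_{j'}$ on which $\gamma$ is not the same scalar. Then $U_j\otimes U_{j'}$ is a non-trivial factor, and each such factor is chosen at most twice.

This gives at least $g/2$ non-trivial factors, a contradiction. So $\gamma=\pm1$, and proposition 8 applies with $K_0=K$.

Suppose that one of the towers is non-trivial, and let $K_i$ be its first term different from $K$. It contains a cyclic extension of $K$ of degree $p$, so
$$(N-1)a\ge(r-N+1)(1-1/p).$$
This gives $a\ge3(1-1/p)\ge2$ for odd $p$, and $a\ge71/6$ for $p=2$, contrary to the hypothesis. Hence $\tilde G$ preserves every pair $\{\pm\tau\}$, and so acts on $T/NT$ through $\{\pm1\}$. The kernel is the required model. ∎

## 6. Theta functions and their values

We now pass from $p$-torsion to $\ell$-torsion.

**LEMMA 11.** — *Let $u:Y\to Y'$ be an isogeny of abelian varieties over $\kappa$, and let $\Theta$ be a line bundle defining a principal polarisation of $Y'$. Let $\mathcal M$ be a line bundle on $Y$ such that $u^*\Theta\otimes\mathcal M^{-1}$ is ample. Then no non-zero section of $\mathcal M$ vanishes on the scheme $\ker u$.*

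The vector bundle $u_*\mathcal O_Y$ is translation-invariant, so it has a filtration with quotients $\beta_i\in\operatorname{Pic}^0(Y')$ [11, 4.17]. Translate $\Theta$ so that the divisor of each $\Theta\otimes\beta_i$ avoids the origin. By induction on the filtration, the sections of $\Theta\otimes u_*\mathcal O_Y$ inject into its fibre at the origin. In other words, no non-zero section of $u^*\Theta$ vanishes on $\ker u$. Now multiply a given section of $\mathcal M$ by a non-zero section of $u^*\Theta\otimes\mathcal M^{-1}$. ∎

Fix a model of $A$ over some $K'$. Let $L'$ be the field cut out by the action of $G_{K'}$ on $\mathcal A_0$. It contains $L_v$, and the model is semistable over it.

The Raynaud extension over $\mathfrak o_{L'}$ [3, II.1–2] is an extension of a principally polarised abelian scheme $\mathcal B$ by a torus with character group $X$. By functoriality, $\operatorname{Gal}(L'|K')$ acts on $X$, and the generic fibre of $\mathcal B$ descends to an abelian variety $B$ over $K'$. The Raynaud extension has the same formal group as $\mathcal A$. Consequently $B$ is ordinary, the Hasse invariant of $\mathcal B$ has valuation $(p-1)h$, and there is an exact sequence of $G_{K'}$-modules
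$$0\to T_B\to T\to X\otimes\mathbf Z_p\to0,$$
where $T_B$ is the analogue of $T$ for $B$.

Let $\mathcal B'=\mathcal B^{(N)}$ be the Frobenius twist, and let $\mathcal P$ be the Poincaré bundle on $\mathcal B'\times\mathcal B'$. Define an abelian scheme $\mathcal Y$, a relatively ample line bundle $\mathcal L$, and an integer $j$ as follows:
$$\begin{aligned}&\mathcal Y=\mathcal B',&&\mathcal L=\mathcal P(x,x),&&j=(p-1)/2&&(p\ne2),\\&\mathcal Y=\mathcal B'\times\mathcal B',&&\mathcal L=\mathcal P(x,x)\otimes\mathcal P(x,y)\otimes\mathcal P(y,y),&&j=1&&(p=2).\end{aligned}$$
On the generic fibre these are defined over $K'$. In both cases, the kernel of the polarisation defined by $\mathcal L$ is $B[\ell]$ as a Galois module.

Let $u:\mathcal Y\to\mathcal B^{\ell-1}$ be the iterated Verschiebung, and let $Z$ be its kernel. Then $Z(K^s)=(T_B/NT_B)^{\ell-1}$. The determinant of $\operatorname{Lie}u$ has valuation $(p-1)h$ for odd $p$ and $2(h+2h)$ for $p=2$, hence $j\varepsilon$ in both cases.

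Put $W=H^0(\mathcal Y_{\mathfrak o},\mathcal L)$. This is a lattice of a $K'$-space.

**LEMMA 12.** — *For non-zero $\theta\in W$, we have $0\le\min_{z\in Z(K^s)}v(\theta(z))-v_W(\theta)\le\varepsilon$.*

Assume that $v_W(\theta)=0$. The pull-back under $u$ of the principal polarisation is $N$ times the principal polarisation of $\mathcal Y$. Subtracting the class of $\mathcal L^j$ leaves an ample class, with matrix $(1)$ or $\left(\begin{smallmatrix}2&-1\\-1&2\end{smallmatrix}\right)$. By lemma 11, the section $\theta^j$ does not vanish on the special fibre of $Z$.

In formal coordinates $t_i$ at the origin, $Z$ is defined by equations $\sum_{i'}c_{ii'}t_{i'}=0$. By Cramer's rule, $\det(c_{ii'})$ kills every $t_i$ on $Z$. It therefore vanishes at the non-zero points of the identity component of $Z$, and its value at the origin has valuation $j\varepsilon$. By translation, every function on $Z(K^s)$ whose values have valuation $\ge j\varepsilon$ is regular on $Z_{\mathfrak o}$.

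Trivialise $\mathcal L$ on $Z$. If all values of $\theta^j$ had valuation $>j\varepsilon$, it would vanish on the special fibre of $Z$. ∎

**LEMMA 13.** — *For every $x\in X/\ell X$, there is $\tau\in T/NT$ such that $K'(x)\subset K'(\tau)$.*

Choose an invariant positive definite form on $X$, and a lift $\tilde x$ of $x$ of minimal length. Suppose that $\gamma\tilde x=\tilde x-Ny$ with $y\in X$. Equality of lengths gives $2(\tilde x,y)=N(y,y)$, and minimality gives $2(\tilde x,y)\le\ell(y,y)$. Since $N>\ell$, we get $y=0$. So any lift $\tau$ of $\tilde x\bmod N$ will do. ∎

**PROPOSITION 14.** — *Put $\delta_T=\max_{\tau\in T/NT}\delta(K'(\tau)|K')$.*

*(a) We have $\delta\le\delta(K'|K)+4\varepsilon+(4\ell-2)\delta_T$.*

*(b) If $K'=K$, if $G_K$ acts trivially on $T/NT$, and if $2N\varepsilon<1$, then $v$ is tame.*

For $Q\in B[\ell]$, translation by $Q$ lifts to $\mathcal L$ over $K'(Q)$ and defines an operator $U_Q$ on theta functions. A scalar multiple of $U_Q$ is an automorphism of $W$. For distinct $Q$, the reductions of these automorphisms are eigenvectors with distinct characters for conjugation by the theta group, so they are linearly independent. The conjugates of $U_Q$ are therefore orthogonal in $\operatorname{End}W$, and lemma 4(a) gives
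$$\mathfrak d(K'(Q)|K')\le2\operatorname{sp}(W).\tag{3}$$

By lemma 12, the spread between $W$ and the lattice induced by $\bigoplus_z\mathcal L_z$ is at most $\varepsilon$. Lemma 4(b) then gives
$$\operatorname{sp}(W)\le\varepsilon+\max_z\mathfrak d(K'(z)|K')+v(\pi_{K'}).$$
Apply these two inequalities over $K'K_{(m)}$ and let $m\to\infty$. By lemma 1(c) and (d),
$$\delta(K'(Q)|K')\le2\varepsilon+2(\ell-1)\delta_T.$$

The wild inertia subgroup of $\operatorname{Gal}(L'|K')$ is a $p$-group of automorphisms of $\mathcal A_0$, so it acts faithfully on $B[\ell]\oplus X/\ell X$. A finite group acting faithfully on a finite vector space of coprime order has two vectors with trivial joint stabiliser [7, Theorem 1.1]. Thus $L'$ is tame over a field $K'(Q_1,x_1,Q_2,x_2)$. By lemmas 13 and 1(d),
$$\delta(L'|K')\le2\bigl(2\varepsilon+2(\ell-1)\delta_T+\delta_T\bigr),$$
which proves (a).

For (b), extend scalars along the $N$-th power map of $K^s$. This multiplies spreads by $N$, and the twisted operators $U_Q$ still have orthogonal conjugates. The line $\mathcal L_z$ becomes $\mathcal L_z^{\otimes N}$, which is canonically trivial because $\mathcal P$ is biadditive and $Nz=0$. All the points $z$ are rational, so $\bigoplus_z\mathcal L_z^{\otimes N}$ is a rational lattice.

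The twisted form of (3) now reads $\mathfrak d(K(Q)|K)\le2N\varepsilon<1$. Hence $K(Q)|K$ is tame for every $Q$. By lemma 13, the action on $X/\ell X$ is trivial. So the wild inertia subgroup of $\operatorname{Gal}(L'|K)$ is trivial. ∎

## 7. Wild valuations

We first treat the primes which are small compared with $g$.

**PROPOSITION 15.** — *Assume $(*)$. If $v$ is wild, then $b+(g-9)h\ge1$.*

Corollary 9 and proposition 14(a) give $\delta\le8h+\frac{14}3a$ for odd $p$, and $\delta\le24h+\frac{21}5a$ for $p=2$. In both cases $\delta\le24h+5a$. By (1),
$$(g+1)h=a-b\le a+\delta\le6a+24h.$$
Hence $10h\le60a/(g-23)\le a/2$, and so
$$b+(g-9)h=a-10h\ge a/2.$$

It remains to show that $a\ge2$. Suppose not, and use the model of corollary 10. Then $\delta\le4\varepsilon$ by proposition 14(a), so $(g+1)h<2+4\varepsilon$. It follows that
$$2N\varepsilon=4ph<\frac{8p}{g-7}\le1\quad(p\ne2),\qquad2N\varepsilon=48h<\frac{96}{g-23}<1\quad(p=2).$$
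By proposition 14(b), $v$ is tame, a contradiction. ∎

If $150\le g<8p+7$, then $p\ge19$ and $2g<p(p-1)$. The next proposition covers this range.

**PROPOSITION 16.** — *Assume that $p\ge19$ and $2g<p(p-1)$. If $v$ is wild, then $b\ge1$.*

Since $p$ is odd, $H^2(G_K,\mathbf Z/2\mathbf Z)=0$, and $A$ has a model over $K$. So $E$ is a lattice of the $K$-space $E_K$ of invariant differentials of this model. The field $L'$ of §6 is tame over $L_v$. Write $\operatorname{Gal}(L'|K)=P\rtimes\Delta$, with $P$ a $p$-group and $\Delta$ cyclic of order prime to $p$. Put $\mathfrak d=\mathfrak d(L'^\Delta|K)$. By lemma 1, $\mathfrak d\ge\max(1,\delta)$.

*The action of $P$.* The group $P$ acts faithfully on the $\ell$-adic Tate module of $\mathcal A_0$, with rational character and in rank at most $2g$. A rational representation with a non-linear constituent, or with a linear constituent of order $p^2$ or more, has dimension at least $p(p-1)$. Hence $P\cong(\mathbf Z/p\mathbf Z)^n$.

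Filter $\mathcal A_0$ by $P$-stable semi-abelian subvarieties so that each quotient is a torus or an abelian variety on which $\mathbf Q[P]$ acts through one simple factor. Among the characters $P\to\mathbf Z/p\mathbf Z$ which occur, choose a basis $\psi_1,\dots,\psi_n$.

On the invariant differentials of the quotient belonging to $\psi_\nu$, a generator of $\mathbf Z/p\mathbf Z$ has a Jordan block of size at least $(p-1)/2$. For a torus this is clear. For an abelian variety, $H^1_{\rm dR}$ is free over $\kappa[x]/x^{p-1}$, being the reduction of crystalline cohomology. The differentials form a submodule of half the dimension, and a submodule has no more blocks than the whole.

*The filtration.* Choose a full flag $(S_i)$ in $E_K$, and let $E_i$ be the image of $E$ in $(E_K/S_i)\otimes K^s$. Filter $\Omega_K=\operatorname{Sym}^2E_K$ by the subspaces $S_iE_K$. On the graded piece $S_{i+1}/S_i\otimes E_K/S_i$, the lattice $\operatorname{Sym}^2E$ induces a scalar multiple of $E_i$, while $\Omega_K^{\log}$ induces a rational lattice. Let $\rho_i$ be the distance between these two.

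Both $\operatorname{Sym}^2E$ and $\Omega^{\log}_K\otimes\mathfrak o$ lie in $\Omega_{L_v}^{\log}\otimes\mathfrak o$, with colengths $b+\delta$ and $\delta$. By lemma 3(b),
$$\sum_i\rho_i\le b+2\delta.\tag{4}$$

*The contribution of one level.* Put $c=(p-1)/2-i$, and assume that $c\ge2$. Put $j=\lfloor c/2\rfloor$, and let $s_i$ be the least integer with $s_i\,j(c-j)\ge p-1$. We claim that $\mathfrak d\le s_i\rho_i$.

The module $E_i\otimes\kappa$ is a quotient of $E\otimes\kappa$ by a submodule of dimension $i$. It therefore has a filtration whose quotients include, for each $\nu$, a Jordan block $V_\nu$ of size $c$ on which $P$ acts through $\psi_\nu$. Consider the lattice
$$\Lambda=\Bigl(\bigwedge\nolimits^{nj}E_i\Bigr)^{\otimes s_i}.$$
Its reduction has $\bigotimes_\nu(\bigwedge^jV_\nu)^{\otimes s_i}$ as a subquotient.

The element $\sum_{\gamma\in P}\gamma$ acts non-trivially on this subquotient. To see this, it suffices to show that $(\gamma-1)^{p-1}\ne0$ on $(\bigwedge^jV)^{\otimes s_i}$, where $V=\kappa[x]/x^c$ and $\gamma=1+x$. The part of lowest degree of $\gamma-1$ is $x$, acting as a derivation. Apply its $(p-1)$-th power to $(1\wedge x\wedge\dots\wedge x^{j-1})^{\otimes s_i}$. The terms are indexed by $s_i$-tuples of partitions in a $j\times(c-j)$ box, of total size $p-1$, and such tuples exist. Each coefficient is a multinomial coefficient times a product of numbers of standard tableaux. By the hook formula it divides $(p-1)!$, so it is non-zero in $\kappa$.

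Choose a $\Delta$-eigenvector in $\Lambda$, defined over $L'$, whose reduction is not killed by $\sum_{\gamma\in P}\gamma$. This sum lies in every non-zero left ideal of $\kappa[P]$, so the $P$-translates of the reduction are linearly independent. Multiply the vector by a power of a $\Delta$-eigenuniformiser of $L'$ to make it $\Delta$-invariant. Its conjugates over $K$ are then orthogonal. Lemmas 4(a) and 3(a) give $\mathfrak d\le\operatorname{sp}(\Lambda)\le s_i\rho_i$, as claimed.

*The sum.* The sequence $s_0,s_1,\dots$ begins with $1,1,1$ for $p\ge29$, with $1,1,2,2$ for $p=23$, and with $1,2,2,2,3,5$ for $p=19$. In all cases $\sum1/s_i\ge3$. So (4) gives $b\ge3\mathfrak d-2\delta\ge\mathfrak d\ge1$. ∎

## 8. Tame valuations

Here the argument is that of Tai [13]. We include it in a form which treats the interior and the boundary together.

**PROPOSITION 17.** — *Let $g\ge6$. If $v$ is tame and $L_v\ne K$, then $b\ge1$.*

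Let $e=[L_v:K]$, and let $\gamma\in H$ be an element of order prime to $p$ lifting a generator of $\operatorname{Gal}(L_v|K)$. Thus $\gamma\ne\pm1$. Identify the roots of unity in $\kappa$ with the prime-to-$p$ part of $\mathbf Q/\mathbf Z$, in such a way that $\gamma$ acts on a uniformiser $\pi$ of $L_v$ by $1/e$. Let $c_1,\dots,c_g$ be its eigenvalues on $E\otimes\kappa$.

Over $\mathfrak o_{L_v}$, the lattice $\operatorname{Sym}^2E$ has a basis of eigenvectors. It lies in $\Omega_K^{\log}\otimes\mathfrak o_{L_v}$, where an eigenvector with eigenvalue $j/e$, for $0\le j<e$, is divisible by $\pi^j$. Writing $\|\cdot\|$ for the distance to $\mathbf Z$, we get
$$b\ge\sum_{i\le j}\|c_i+c_j\|.$$

The multiset $\{\pm c_i\}$ is stable under $\hat{\mathbf Z}^\times$. Indeed, $\gamma$ has an integral characteristic polynomial on the character group of the toric part of $\mathcal A_0$, and on the crystalline cohomology of the abelian part.

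Suppose that $x_1,\dots,x_n\in\mathbf Q/\mathbf Z$ are non-zero and that $\{\pm x_i\}$ is stable. Then $\prod2\sin(\pi\|x_i\|)\ge1$, because its square is a non-zero integer. The inequality of the means and the concavity of the sine give $\sum\|x_i\|\ge n/6$.

Let $I$ be the set of $i$ with $2c_i\ne0$, and let $n$ be its cardinality. If $n>0$, apply the last remark to $(2c_i)_{i\in I}$, and to $(c_i+c_j)_{i\in I}$ for each $j\notin I$. This gives $b\ge n(g-n+1)/6\ge g/6\ge1$. If $n=0$, both $0$ and $1/2$ occur among the $c_i$, because $\gamma\ne\pm1$. Then $b\ge(g-1)/2\ge1$. ∎

## 9. The Kodaira dimension

Let $g\ge150$, and let $\chi$ and $w$ be as in lemma 5. Choose a sufficiently divisible $m$. For every modular form $f$ of weight $m$, the form
$$\Phi(f)=f\cdot\chi^{9m/w}\cdot\mathrm{Ha}^{(g-9)m/(p-1)}$$
has weight $m(g+1)$. We check condition (2) at an arbitrary divisorial valuation $v$.

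If $L_v\ne K$, then $b+(g-9)h\ge1$, by proposition 15, 16 or 17. So $v(\Phi(f))+mb\ge m$.

If $L_v=K$, then $b\ge0$, and $A$ defines a point of $\overline{\mathcal A}_g$ over $\mathfrak o_K$. If this point meets $D$, then $v(\chi^{9m/w})\ge m$. If it does not, then $\operatorname{Sym}^2E$ consists of differentials without logarithmic poles, and $b\ge1$. Condition (2) holds in both cases.

Thus every $\Phi(f)$ is regular. The ratios of these forms are the ratios of the forms $f$, and they generate $F$. Together with the classical case of characteristic 0, this proves:

**THEOREM 18.** — *Let $k$ be an algebraically closed field of any characteristic, and let $g\ge150$. The coarse moduli space $A_g$ of principally polarised abelian varieties of dimension $g$ over $k$ is of general type.*

**COROLLARY 19.** — *For $g\ge150$, the variety $A_g$ is not separably uniruled. In particular, it is neither stably rational nor separably unirational.*

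A divisorial valuation of a finite separable extension of $F$ restricts to a divisorial valuation of $F$. So a non-zero regular form pulls back to a non-zero regular form. A variety of the form $V\times\mathbf P^1$ has none. ∎

*Remark 20.* — We do not expect the bound 150 to be optimal. The argument does not decide the case $7\le g<150$ in characteristic 2 or 3. Nor does it exclude inseparable parametrisations of $A_g$.
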